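# Coarse cohomology determines asymptotic dimension up to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a countable group has finite homological dimension $n$ and finite asymptotic dimension, then its asymptotic dimension is $n$ or $n+1$. We prove that the lower value holds for closed aspherical manifolds, and that asymptotic dimension equals virtual cohomological dimension for mapping class groups, arithmetic groups and Coxeter groups. The upper value also occurs: we construct a group $H$ with a finite two-dimensional classifying space and $\operatorname{asdim}H=\operatorname{asdim}(H\times\mathbb Z)=3$. This answers two questions of Dranishnikov.

## 1. Introduction

Roe [Ro] and Banerjee [Ba] compute the coarse cohomology $HX^*$ of a space that is uniformly contractible, or uniformly contractible at infinity, from its ordinary cohomology at infinity. For a group $G$ of type FP, the top degree in which $HX^*(G)=H^*(G;\mathbb ZG)$ is nonzero is the cohomological dimension $\operatorname{cd}G$ (see [Ma]). It equals the homological dimension $\operatorname{hd}G$. We ask whether this invariant determines Gromov's asymptotic dimension, in the way that cohomological dimension determines finite covering dimension in Alexandroff's theorem.

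**Previous results.** Dranishnikov [D1] proved $\operatorname{cd}G\le\operatorname{asdim}G$ for groups of type FP. The right side can be infinite, even for closed aspherical manifolds [Sap]. In the introduction of [D1] he raised two questions.

1. Is $\operatorname{asdim}G=\operatorname{cd}G$ for torsion-free finitely presented groups of finite asymptotic dimension?
2. Is $\operatorname{asdim}(G\times\mathbb Z)=\operatorname{asdim}G+1$ for finitely generated groups?

He disproved the analogue of the second formula for metric spaces.

Equality with the (virtual) cohomological dimension is known for virtually torsion-free hyperbolic groups [BM, BL], polycyclic groups [DS], mapping class groups in genus at most two [BF], and surface braid groups [LM], among others. For general mapping class groups, finiteness is due to Bestvina–Bromberg–Fujiwara [BBF], and Behrstock–Hagen–Sisto [BHS] gave a bound quadratic in the complexity of the surface. For arithmetic groups the dimension of the symmetric space is an upper bound [Ji]. For right-angled Coxeter groups so is the dimension of the Davis complex [D2]. To my knowledge, no general bound on a finite asymptotic dimension in terms of cohomological dimension was known.

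**New results.** Countable groups carry proper left-invariant metrics.

**Theorem A.** *Let $G$ be a countable group with $\operatorname{hd}G=n<\infty$. If $G$ has finite asymptotic dimension, or merely finite decomposition complexity, then*
$$n\le \operatorname{asdim}G\le n+1 .$$

A *bounded geodesic combing* of a metric space consists of a point $o$ and unit-speed geodesics $\gamma_x$ from $o$ to each $x$, constant after they reach $x$, such that $d(\gamma_x(t),\gamma_y(t))\le Cd(x,y)+C$ for a fixed $C$. CAT(0) spaces and injective metric spaces [La] have such combings.

**Theorem B.** *Let $G$ be of type FP, with $\operatorname{cd}G=n$ and $\operatorname{asdim}G<\infty$. Then $\operatorname{asdim}G=n$ if either*

* *(a) the $\ell^2$-Betti number $b_n^{(2)}(G)$ vanishes, or*
* *(b) $G$ acts isometrically, metrically properly and coboundedly on a space with a bounded geodesic combing.*

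**Corollary C.**

1. *If $M$ is a closed aspherical $n$-manifold, then $\operatorname{asdim}\pi_1M$ is $n$ or $\infty$.*
2. *Mapping class groups of orientable finite-type surfaces satisfy $\operatorname{asdim}=\operatorname{vcd}$. In particular $\operatorname{asdim}\operatorname{Mod}(S_g)=4g-5$ for $g\ge2$.*
3. *An arithmetic subgroup of a connected semisimple $\mathbb Q$-group $\mathbf G$ with symmetric space $S$ has asymptotic dimension $\dim S-\operatorname{rank}_{\mathbb Q}\mathbf G$. In particular $\operatorname{asdim}\mathrm{SL}_n(\mathbb Z)=\binom n2$.*
4. *Finitely generated Coxeter groups satisfy $\operatorname{asdim}=\operatorname{vcd}$. So do cocompactly cubulated groups and hierarchically hyperbolic groups, whenever their vcd is finite.*
5. *If $G$ is of type FP and $\operatorname{asdim}G<\infty$, then $\operatorname{asdim}(G\times\mathbb Z)=\operatorname{cd}G+1$.*

Nevertheless, both of Dranishnikov's questions have negative answers, and Theorem A is sharp.

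**Theorem D.** *There is a group $H$ with a finite $2$-dimensional classifying space such that $\operatorname{asdim}H^k=2k+1$ for every $k\geq1$. Moreover $\operatorname{asdim}(H\times\mathbb Z)=\operatorname{asdim}H=3$.*

The proofs start from Dranishnikov's observation [D1] that lowering the dimension of a cover requires a *bounded integral* primitive of an obstruction cocycle. We show that a bounded *real* primitive always exists above the homological dimension. What remains is to round a real cocycle to an integral one. This is automatic above degree $n$. In degree $n$ it holds under the hypotheses of Theorem B, and it fails for $H$.

## 2. Cochains at a finite scale

Let $X$ be a metric space, with infinite distances allowed. Let $C_k$ be the free abelian group on $X^{k+1}$, with the usual boundary. Let $C_*^r$ be the subcomplex spanned by tuples of diameter at most $r$.

A *cochain at scale $r$* is a homomorphism $\phi:C^r_k\to\mathbb R$. Its supremum norm on tuples is $\|\phi\|_r$. It is *supported on* $U\subset X$ if it vanishes on tuples with no vertex in $U$. We write compositions by juxtaposition, so $\delta\phi=\phi\partial$. Integer and fractional parts $\lfloor\phi\rfloor$, $\{\phi\}$ are taken on basis elements.

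A homomorphism $T:C_k^r\to C_l$ is *controlled* if there is $R$ such that, for every tuple $\sigma$, we have $\|T\sigma\|_1\le R$ and all vertices of $T\sigma$ lie within $R$ of $\sigma$. Any two degreewise controlled, augmentation-preserving chain maps $a,b:C^r_*\to C_*$ are joined by a controlled chain homotopy. Indeed, define $T\sigma$ inductively as the cone on $a\sigma-b\sigma-T\partial\sigma$ from the first vertex of $\sigma$, as in [Ba, §3].

Give simplicial complexes the $\ell^1$ metric in barycentric coordinates. A map $f:X\to N$ is *$(r,\eta)$-slow* if $\|f(x)-f(x')\|_1\le\eta$ whenever $d(x,x')\le r$. It is *cobounded* if the sets $\{f_v>0\}$, for $v$ a vertex, have diameters bounded by some $D$. We use the standard characterization (see [BD]): $\operatorname{asdim}X\le m$ if and only if, for all $r,\eta>0$, there is a cobounded $(r,\eta)$-slow map to a complex of dimension at most $m$.

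We always replace $N$ by the smallest subcomplex containing $f(X)$. Order its vertices and choose points $x_v$ with $f_v(x_v)>0$. Then $v\mapsto x_v$ defines a chain map
$$j:C_*(N)\to C_*^{2D}.$$

The next lemma is a discrete version of Whitney forms.

**Lemma 2.1.** *Let $f:X\to N$ be $(r,\eta)$-slow, where $\dim N\le m$ and $\eta<\kappa:=1/(2m+2)$. There are a map $g:X\to N^{(0)}$ inducing a chain map $g:C^r_*\to C_*(N;\mathbb Z)$, a chain map $\lambda:C_*^r\to C_*(N;\mathbb R)$, and a homotopy $P$ with $g-\lambda=\partial P+P\partial$, such that for each tuple $\sigma\in C_k^r$:*

1. *$\|\lambda\sigma\|_1\le(4\eta)^k$ and $\|P\sigma\|_1\le k+1$;*
2. *if a vertex $v$ occurs in $g\sigma$, $\lambda\sigma$ or $P\sigma$, then $f_v>\kappa$ at some vertex of $\sigma$.*

*Proof.* The vector $((f_v(x)-\kappa)_+)_v$ has mass at least $1/2$. Normalize it to a probability vector $\lambda(x)$, and let $g(x)$ be any vertex in its support. Then $\|\lambda(x)-\lambda(x')\|_1\le4\eta$ when $d(x,x')\le r$.

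Regard oriented simplices of $N$ as exterior products of vertices. For $\sigma=(x_0,\dots,x_k)$ put
$$\lambda\sigma=\lambda(x_0)\wedge\dots\wedge\lambda(x_k),\qquad g\sigma=g(x_0)\wedge\dots\wedge g(x_k),$$
$$P\sigma=\sum_i(-1)^i\lambda(x_0)\wedge\dots\wedge\lambda(x_i)\wedge g(x_i)\wedge\dots\wedge g(x_k).$$
Statement 2 is clear. Since $\eta<\kappa$, every vertex involved lies in the support of $f(x_0)$, so these are chains in $N$. The homotopy formula is the usual prism identity. For statement 1, use that the $\ell^1$ norm is submultiplicative, after subtracting $\lambda(x_0)$ from the other factors of $\lambda\sigma$. ∎

## 3. Proof of Theorem A

Consider two properties of $X$, for $k\ge1$.

**(P$_k$)** For every $r$ there is a controlled $h:C^r_{k-1}\to C_k$ with $\partial h\partial=\partial$ on $C_k^r$.

**(R$_k$)** There is a constant $B$ such that for every $r$ there is $R\ge r$ with the following property. For every real $k$-cocycle $z$ at scale $R$ supported on a bounded set $U$, there is an integral cocycle $w$ at scale $r$, supported on $N_R(U)$, with $\|z-w\|_r\le B$.

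It is essential that $B$ does not depend on $r$.

**Lemma 3.1.** *Assume (P$_k$). For every $r$ there is $R\ge r$ such that every $k$-cocycle $\phi$ at scale $R$, supported on a set $U$, equals $\delta\psi$ at scale $r$, where $\psi$ is supported on $N_R(U)$ and $\|\psi\|_r\le R\|\phi\|_R$. If $\phi$ is integral, so is $\psi$. Moreover (R$_k$) holds.*

*Proof.* The cycle $\sigma-h\partial\sigma$ bounds its cone, whose diameter is uniformly bounded. So $\psi=\phi h$ works for large $R$. For (R$_k$), write $z=\delta\psi$ and take $w=\delta\lfloor\psi\rfloor$ and $B=k+1$. ∎

**Proposition 3.2.** *Let $m\ge2$. If $\operatorname{asdim}X\le m$ and $X$ has (P$_m$) and (R$_{m-1}$), then $\operatorname{asdim}X\le m-1$.*

*Proof.* Given $r$ and $0<\varepsilon<1$, choose a cobounded $(r,\varepsilon)$-slow map $p:X\to K$ with $\dim K\le m$. Let $D$, $x_v$ and $j$ be the associated data. Put $r_0=2D+1$. Let $r_1$ be given by (R$_{m-1}$) for $r_0$, and let $r_2$ be given by Lemma 3.1 in degree $m$ for $r_1$.

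Now choose a second cobounded map $f:X\to N$, with $\dim N\le m$, which is $(5r_2,\eta)$-slow, where
$$\eta<\kappa,\qquad r_2(4\eta)^m\le1 .$$
Apply Lemma 2.1 to $f$.

*Step 1: a bounded integral primitive.* Fix an oriented $m$-simplex $\Delta$ of $N$, with indicator cochain $1_\Delta$. At scale $r_2$ put
$$c=1_\Delta g,\qquad \omega=1_\Delta\lambda,\qquad\theta=1_\Delta P.$$
Since $\dim N\le m$, both $c$ and $\omega$ are cocycles and $c=\omega+\delta\theta$. Also $\|\omega\|_{r_2}\le(4\eta)^m$ and $\|\theta\|_{r_2}\le m$. All three cochains are supported on the bounded set
$$U=\bigcap_{u\in\Delta^{(0)}}N_{r_2}(\{f_u>\kappa\}).$$

By Lemma 3.1, at scale $r_1$ we have $c=\delta b_0$ with $b_0$ integral, and $\omega=\delta\psi$ with $\|\psi\|_{r_1}\le1$. Thus $b_0-\theta-\psi$ is a real cocycle supported on $N_{r_2}(U)$. Round it to an integral cocycle $w$ using (R$_{m-1}$). At scale $r_0$, the integral cochain $b_\Delta=b_0-w$ satisfies
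$$\delta b_\Delta=c,\qquad\|b_\Delta\|_{r_0}\le B+m+1,$$
and it is supported on $N_{2r_2}(U)$.

*Step 2: obstruction theory.* Pull $c$ and $b_\Delta$ back to $K$ by $j$. The assignment $v\mapsto g(x_v)$ is a simplicial map $\gamma:K\to N$, and $c=\gamma^*1_\Delta$.

Call a simplex of $K$ *$\Delta$-interior* if $f(x_v)$ lies in the interior of $\Delta$ for each of its vertices $v$. Such a simplex determines $\Delta$, and $\gamma$ maps it into $\Delta$. By the support of $b_\Delta$ and the slowness of $f$, every simplex containing an $(m-1)$-simplex on which $b_\Delta\neq0$ is $\Delta$-interior. In particular this holds for every simplex that $\gamma$ maps onto $\Delta$.

On each $(m-1)$-simplex $\tau$ with $b_\Delta(\tau)\ne0$, change $\gamma$ relative to $\partial\tau$ by the element $-b_\Delta(\tau)$ of $\pi_{m-1}(\partial\Delta)=\mathbb Z$. The boundary of a $\Delta$-interior $m$-simplex $\sigma$ now maps to $\partial\Delta$ with degree $c(\sigma)-\delta b_\Delta(\sigma)=0$. Extend the map over $\sigma$ with values in $\partial\Delta$. Doing this for all $\Delta$, and leaving the other simplices alone, gives a map $\gamma':K\to N^{(m-1)}$.

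Each modification is specified by a vertex map between ordered simplices and at most $m+1$ integers of size at most $B+m+1$. Fix piecewise linear choices for these finitely many cases. Then $\gamma'$ is $\Lambda$-Lipschitz on each simplex, where $\Lambda$ depends only on $m$ and $B$.

If two points of $K$ are at distance $d<2$, their normalized coordinatewise minimum lies in both their carriers and within $d$ of each. Hence $\gamma'p$ is $(r,2\Lambda\varepsilon)$-slow. It is cobounded, because $(\gamma'p)_u(x)>0$ implies $x\in N_D(\{f_u>0\})$. As $r$ and $\varepsilon$ were arbitrary, $\operatorname{asdim}X\le m-1$. ∎

**The upper bound in Theorem A.** For $X=G$, the complex $C_*$ is a free $\mathbb ZG$-resolution of $\mathbb Z$, and each $C^r_k$ is finitely generated. If $k>n$, then $C_{k-1}/\partial C_k$ is flat. Villamayor's criterion [Lam, Theorem 4.23] therefore gives a $G$-map $C_{k-1}\to\partial C_k$ fixing any prescribed finite subset of $\partial C_k$. Take that subset to generate $\partial C_k^r$, and lift the map to $h:C_{k-1}\to C_k$. Equivariant maps are controlled, so (P$_k$) holds for all $k>n$.

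The same holds for any disjoint union $X$ of subspaces of $G$, placed at infinite distance from one another: compose $h$ with nearest-point retractions onto the subspaces. By Lemma 3.1 and Proposition 3.2, every such $X$ satisfies
$$\operatorname{asdim}X<\infty\ \Longrightarrow\ \operatorname{asdim}X\le n+1.\tag{1}$$

Finite decomposition complexity [GTY] is defined by transfinite induction, starting from uniformly bounded families. A family is admitted if, for every $r$, its members are unions of two $r$-disjoint unions of members of a previously admitted family. We claim that every admitted family of subspaces of $G$ has asymptotic dimension at most $n+1$, uniformly. By induction, for each $r$ its members are covered by $2(n+2)$ uniformly bounded $r$-disjoint collections. So its asymptotic dimension is finite, and (1) proves the claim.

**The lower bound.** For type FP this is in [D1]. The general case uses function coefficients in the spirit of [Sau]. Suppose $\operatorname{asdim}G<n$. Given $r$, apply Lemma 2.1 to a cobounded map with $\dim N<n$. The controlled chain map $jg$ vanishes in degree $n$. So the inclusion $C_n^r\to C_n$ equals $\partial T+T\partial$ with $T$ controlled.

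Let $\mathcal A$ be the ring of integer $G\times G$ matrices with bounded entries and support within bounded distance of the diagonal. The invariant matrices form a copy of $\mathbb ZG$. Controlled maps between the modules $C^r_k$ are finite matrices over $\mathcal A$. Hence the identity above gives $H_n(G;M')=0$ for every $\mathcal A$-module $M'$.

The $\mathbb ZG$-module $\mathcal A/\mathbb ZG\cong(\ell^\infty(G,\mathbb Z)/\mathbb Z)\otimes\mathbb ZG$ is flat, since the first factor is torsion-free. So every $\mathbb ZG$-module $M$ embeds in $M'=\mathcal A\otimes_{\mathbb ZG}M$. As $H_{n+1}(G;-)=0$, the group $H_n(G;M)$ embeds in $H_n(G;M')=0$. This contradicts $\operatorname{hd}G=n$. ∎

## 4. Rounding in the top degree

Let $F_*$ be a finitely generated projective resolution of $\mathbb Z$ over $\mathbb ZG$, of length $n\ge1$, with $F_n$ and $F_{n-1}$ free. A group of type FP with $\operatorname{cd}G=n$ has one. For $n\geq2$ add elementary projective complexes, and for $n=1$ the group is free.

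Fix bases $(e_i)$ of these two modules. Call the elements $ge_i$ *cells*, located at $g$. For finitely supported real $n$-cochains, write $z\sim_R z'$ if
$$z-z'=w+\delta u,$$
where $w$ is integral, $u$ is real, and both are supported within distance $R$ of the support of $z$. This relation is transitive at the cost of a bounded increase in $R$. Consider the following condition.

**(S)** For every $\varepsilon>0$ there is $R$ such that every finitely supported real $n$-cochain $z$ satisfies $z\sim_R z'$ for some $z'$ with $\|z'\|_\infty\le\varepsilon$.

**Proposition 4.1.** *If $\operatorname{asdim}G<\infty$, then $\operatorname{asdim}G\le n$ if and only if (S) holds.*

*Proof.* Choose equivariant, mutually inverse chain homotopy equivalences $\alpha:C_*\to F_*$ and $\beta:F_*\to C_*$.

Assume (S). By Theorem A and Proposition 3.2, it suffices to prove (R$_n$). Write $1-\beta\alpha=\partial T+T\partial$ with $T$ equivariant. Given $r$, choose $\varepsilon$ so that $\varepsilon\|\alpha\sigma\|_1\le1$ for all tuples $\sigma\in C_n^r$. Let $z$ be a cocycle at a sufficiently large scale, supported on a bounded set $U$. By (S), $z\beta=w+\delta u+z'$ with $\|z'\|_\infty\le\varepsilon$. At scale $r$ we get
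$$z=w\alpha+\delta(u\alpha+zT)+z'\alpha .$$
The integral cocycle $w\alpha+\delta\lfloor u\alpha+zT\rfloor$ differs from $z$ by at most $n+2$. It is supported within a distance of $U$ that depends only on $r$. This proves (R$_n$).

Conversely, assume $\operatorname{asdim}G\le n$. Choose $r$ with $\beta(F_*)\subset C^r_*$. Apply Lemma 2.1 to a cobounded $(r,\eta)$-slow map with $\dim N\le n$. Given $z$, put $a=z\alpha j$. Since $\alpha\beta\simeq1$, and $jg$ is homotopic to the inclusion by a controlled homotopy, $z$ is cohomologous to $ag\beta$. Since $N$ has no $(n+1)$-simplices,
$$ag\beta=\lfloor a\rfloor g\beta+\delta(\{a\}P\beta)+\{a\}\lambda\beta .$$
All these operations enlarge supports by an amount independent of $z$. The first term is integral. The last has norm $O(\eta^n)$, with a constant depending only on $\beta$. This proves (S). ∎

### Vanishing top $\ell^2$-Betti number

We need a form of the Komlós theorem of Guo–Fang–Lu [GFL]. For completeness we include a proof, adapted from Karingula–Lovett [KL].

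**Lemma 4.2.** *Let $v_1,\dots,v_k\in\mathbb R^d$ satisfy $\|v_i\|_2\le1$, and let $z_1,\dots,z_k\in\mathbb R$. There are $t_i\in z_i+\mathbb Z$ with $\|\sum t_iv_i\|_\infty\le4\pi$.*

*Proof.* We first prove a claim by induction on $k$. Let $p$ be a compactly supported probability density on $\mathbb R^d\times\{0,1\}^l$, with mean $\mu$, such that $\|p(\cdot+4v_i)-p\|_1\le1$ for all $i$. Then there are $t_i\in z_i+\mathbb Z$ with $\mu+\sum t_iv_i\in\operatorname{conv}\{p>0\}$.

The case $k=0$ is clear. For $k>0$, put $p_\pm(x)=p(x\pm2v_k)$ and
$$p'(x,0)=\tfrac12\max(p_+(x),p_-(x)),\qquad p'(x,1)=\tfrac12\min(p_+(x),p_-(x)).$$
Sorting two numbers does not increase $\ell^1$ distances, so $p'$ satisfies the hypothesis. Its mean is $(\mu,b)$ with $b\ge1/4$. By induction, there is $y=\mu+\sum_{i<k}t_iv_i$ such that $(y,b)$ is a convex combination of points of $\{p'>0\}$.

At such a point $(x,0)$, at least one of $x\pm2v_k$ lies in $\{p>0\}$. At such a point $(x,1)$ both do, and these points have total weight $b$. So $y+tv_k\in\operatorname{conv}\{p>0\}$ for all $t$ in a closed interval of length $4b\ge1$. This interval meets $z_k+\mathbb Z$, proving the claim.

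Now let $\Psi$ be the $L^2$-normalization of $\prod_i\cos(x_i/8)$ on $[-4\pi,4\pi]^d$, extended by zero. Its partial derivatives are orthogonal and have norm $1/8$. For $p=\Psi^2$ we obtain
$$\|p(\cdot+4v_i)-p\|_1\le2\|\Psi(\cdot+4v_i)-\Psi\|_2\le8\|\partial_{v_i}\Psi\|_2\le1 .$$
The mean of $p$ is zero, so the claim applies. ∎

**Proof of Theorem B(a).** The hypothesis says that $\partial$ is injective on $\ell^2$ $n$-chains. So coboundaries of finitely supported cochains are dense in $\ell^2$. Given $\varepsilon$, choose equivariantly for each $n$-cell $e$ a finitely supported $u_e$ such that $v_e=1_e-\delta u_e$ has $\|v_e\|_2\le\varepsilon/(4\pi)$.

Given $z$, Lemma 4.2 provides $t_e\in z(e)+\mathbb Z$, for $e\in\operatorname{supp}z$, with $\|\sum t_ev_e\|_\infty\le\varepsilon$. Then
$$z-\sum t_ev_e=\sum(z(e)-t_e)1_e+\delta\sum t_eu_e .$$
This proves (S). ∎

### Combings

**Proof of Theorem B(b).** Put $\ell(g)=d(o,go)$. For each integer $i\ge0$, choose $\phi_i(g)\in G$ whose orbit point is uniformly close to $\gamma_{go}((\ell(g)-i)_+)$. Each $\phi_i$ is at bounded distance from the identity. It sends sets of diameter at most $r$ to sets of diameter bounded in terms of $r$ alone.

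Put $\Phi_i=\alpha\phi_i\beta:F_*\to F_*$. There is a constant $C$, independent of $i$, such that for each $n$-cell $e$,
$$\|\Phi_ie\|_1\le C,\qquad |\ell(e')-(\ell(e)-i)_+|\le C\quad\text{for all cells }e'\text{ in }\Phi_ie .\tag{2}$$
Controlled homotopies give $z\sim_Rz\Phi_i$, with $R$ depending only on $i$.

Fix a large integer $M$. Condition (S) is translation invariant, so we may assume that $\ell>2C$ on the support of $z$. For each cell $e$, choose $0\le i(e)<M$ with $\lfloor\ell(e)\rfloor+i(e)\in M\mathbb Z$. Put
$$z_1=\sum_ez(e)\,1_e\Phi_{i(e)},\qquad z'=\frac1M\sum_{i=0}^{M-1}\{z_1\}\Phi_i .$$
Then $z\sim_Rz'$, with $R$ depending only on $M$.

By (2), on the support of $z_1$ the function $\ell$ exceeds $C$ and is within $C+1$ of $M\mathbb Z$. So $\{z_1\}(\Phi_ie)\ne0$ forces $\ell(e)-i$ to be within $2C+1$ of $M\mathbb Z$. For a given $e$, this allows at most $4C+3$ values of $i$. Thus $\|z'\|_\infty\le C(4C+3)/M$, which proves (S). ∎

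**Proof of Corollary C.** We pass freely to subgroups of finite index.

(1) For $n\geq 1$, Poincaré duality gives $b_n^{(2)}=b_0^{(2)}=0$.

(2) and (4) Finiteness of the asymptotic dimension is proved in [BBF, DJ, W, BHS]. Coxeter groups and cocompactly cubulated groups are CAT(0). Hierarchically hyperbolic groups, including mapping class groups, act properly and coboundedly on injective spaces [HHP]. All these groups are combable, hence of type $F_\infty$ [Al], and so virtually of type FP when their vcd is finite. Apply B(b). Coxeter groups have finite vcd, and the vcd of mapping class groups is computed in [Ha].

(3) These groups are virtually of type FP with the stated vcd [BS], and have finite asymptotic dimension [Ji]. Their $\ell^2$-Betti numbers vanish outside degree $\frac12\dim S$ [Bo, Ga]. So B(a) applies unless $\dim S=2\operatorname{rank}_{\mathbb Q}\mathbf G$. We always have $\dim S\ge2\operatorname{rank}_{\mathbb R}\mathbf G$, with equality only for products of hyperbolic planes. In the exceptional case the two ranks therefore agree, and the group is virtually a product of free groups. Then B(b) applies.

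(5) All $\ell^2$-Betti numbers of $G\times\mathbb Z$ vanish. ∎

## 5. Proof of Theorem D

The group $H$ will act on a level set in a three-dimensional cube complex. We show that this level set has enough $\ell^1$-cycles to contradict (S).

### 5.1 The group

Cut an oriented $2$-sphere along three parallel circles $c_1,c_2,c_3$ into regions $R_0,\dots,R_3$. Orient the circles so that $\partial R_i=c_{i+1}-c_i$, with $c_0=c_4=0$. Attach a pair of pants $\Pi$ along the circles so that $\partial\Pi=c_1+c_2+c_3$. Call the result $L$. Its $2$-cycles are
$$z=\sum_{i=0}^3(x+iy)R_i+y\Pi .\tag{3}$$

Choose disjoint arcs $\alpha_1,\alpha_2$ in $\Pi$, with $\alpha_i$ joining $c_i$ to $c_{i+1}$. Close up $\alpha_i$ by an arc across $R_i$, and attach a disc along the resulting loop. This gives $L^+\supset L$.

Mark four points, called *ports*: the *sphere ports* $s^+\in R_0$ and $t^-\in R_3$, and the *pants ports* $s^-,t^+\in\Pi$. The coefficients of the cycle (3) at the ports are
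$$z(s^+)=x,\qquad z(t^-)=x+3y,\qquad z(s^-)=z(t^+)=y.\tag{4}$$

Triangulate $L^+$ compatibly with all these pieces. Arrange that the ports are vertices of equal degree, whose closed stars are disjoint and miss the circles and arcs. After barycentric subdivision, $L^+$ is flag and $L$ is a full subcomplex. The links $\beta_p$ of the ports $p$ are full cycles of equal length. We need two properties.

**(L1)** *Deleting from $L^+$ the open stars of one sphere port and one pants port leaves a contractible complex.*

Indeed, the punctured $\Pi$ deformation retracts onto $\partial\Pi\cup\alpha_1\cup\alpha_2$. The two discs then collapse from the arcs $\alpha_i$, leaving a punctured sphere.

**(L2)** *For each nonempty simplex $\sigma$ of $L$, every top-dimensional reduced integral cycle of $\operatorname{Lk}_L\sigma$ is the link at $\sigma$ of an integral $2$-cycle of $L$.*

If $\sigma$ is not contained in a circle $c_i$, its link is a sphere, and any one coefficient in (3) can be prescribed. If $\sigma\subset c_i$, a cycle in its link is determined by its coefficients on $R_{i-1}$ and $\Pi$, and these can be prescribed independently.

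Let $A$ be the right-angled Artin group on the non-port vertices of $L^+$. Choose simplicial isomorphisms $\beta_{s^+}\to\beta_{s^-}$ and $\beta_{t^+}\to\beta_{t^-}$, written $a\mapsto a'$. Put
$$G^+=\langle A,s,t\mid as=sa'\ (a\in\beta_{s^+}),\quad at=ta'\ (a\in\beta_{t^+})\rangle .$$
This is the fundamental group of a one-vertex cube complex. It is obtained from the Salvetti complex of $A$ by attaching two cylinders, over the Salvetti complexes of $\beta_{s^+}$ and $\beta_{t^+}$.

For any generator $a$, including $s$ and $t$, write $a^\pm$ for the direction from a vertex $g$ to $ga^{\pm1}$. The vertex link is then $L^+$ with each non-port vertex $a$ doubled into $a^+,a^-$. It is flag, so the universal cover $X^+$ is a three-dimensional CAT(0) cube complex.

Let $\chi:G^+\to\mathbb Z$ send every generator to $1$, and extend it affinely over the cubes of $X^+$. Define
$$H=\ker\chi,\qquad Y=\chi^{-1}(1/2)\subset X^+.$$
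The ascending and descending links of $\chi$ are contractible by (L1). By the Bestvina–Brady Morse lemma [BB, §2], the inclusion $Y\subset X^+$ is a homotopy equivalence. So $H$ acts freely and cocompactly on the contractible $2$-complex $Y$. Also $\operatorname{asdim}H\le3$, since the asymptotic dimension of a CAT(0) cube complex is at most its dimension [W].

The same construction with $L$ in place of $L^+$ gives a subgroup $G\le G^+$ and a convex subcomplex $X\subset X^+$. From now on, cycles in $X$ and $Y$ may have infinite support. Intersecting cubes with $Y$ sends a $3$-cycle $\xi$ of $X$ to a $2$-cycle $\bar\xi$ of $Y$, called its *slice*.

### 5.2 Cycles with summable slices

For an oriented triangle $\Delta$ of $L$, let $O(\Delta)$ be the following product $3$-chain based at $1\in X$. Its factor for a non-port vertex $a$ is the ray $1,a,a^2,\dots$. Its factor for a port $p$ is the single edge in direction $p$. Extend $O$ linearly.

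If $z$ is a $2$-cycle, the triangles containing a port $p$ contribute a *prism* to $O(z)$. This is $z(p)$ times the product of the edge $p$ with the cone on $\beta_p$. The boundary of $O(z)$ consists exactly of the far ends of its four prisms.

The subgroup $\langle s,t\rangle$ is free, and is a retract of $G$. A *flow* is a family of $2$-cycles $z_g$ of $L$, indexed by $g\in\langle s,t\rangle$, such that neighbouring chains $gO(z_g)$ agree on their common prism. This means that
$$z_g(s^+)=\pm z_{gs}(s^-),\qquad z_g(t^+)=\pm z_{gt}(t^-),$$
with fixed signs that will not matter. The sum of the chains $gO(z_g)$, with each prism counted only once, is locally finite and is a $3$-cycle of $X$.

A flow *starts with $z$* if $z_1=z$ and the flow vanishes on each branch of the Cayley tree that leaves $1$ through a port $p$ with $z(p)=0$.

**Lemma 5.1.** *For each integral $2$-cycle $z$ of $L$ there are an integral flow and a real flow starting with $z$. Their cycles $Z(z)$ and $\Xi(z)$ can be chosen so that $\Xi(z)$ has finite $\ell^1$-mass on the cubes meeting $\{\chi\le4\}$.*

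*Proof.* Build the flows outward in the tree. Each new vertex is entered through one port, whose value is prescribed. By (4), any integer value extends to an integral cycle. This gives $Z(z)$. For $\Xi(z)$, treat each branch according to the port through which its first vertex is entered.

* *A sphere port.* Choose the cycle vanishing at the other sphere port. The values at the two pants ports are three times smaller, and these ports lead to vertices entered through sphere ports. Repeat. After $k$ steps there are $2^k$ nonzero cycles, each of size $O(3^{-k})$.
* *The port $s^-$.* The values at $s^-$ and $t^-$ can be prescribed independently. At every vertex entered through one of them, choose the cycle vanishing at the other. The flow then follows only edges along which $\chi$ increases. So only finitely many of its nonzero terms have $\chi(g)\le5$.
* *The port $t^+$.* Choose the cycle vanishing at $t^-$. The two branches that continue are entered through $s^+$ and $s^-$. Apply the preceding cases.

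The chain $gO(\Delta)$ has $O((1+|g|)^3)$ cubes meeting $\{\chi\le4\}$, and none if $\chi(g)>5$. The lemma follows because $\sum_k(1+k)^3(2/3)^k<\infty$. ∎

There is one sphere port and one pants port in each vertical direction. So the same construction works with all signs reversed, using descending rays and the region $\{\chi\ge-4\}$.

### 5.3 Detecting cohomology classes

**Lemma 5.2.** *There is a constant $C$ with the following property. For every real vector space $V$ and every nonzero class $\phi\in H^3_c(X;V)$, there are an integral cycle $\zeta$ and a real cycle $\xi$ such that*
$$\phi(\zeta)=\phi(\xi)\ne0,\qquad\|\bar\xi\|_1\le C .$$

*Proof.* Let $|y|$ be the combinatorial distance from $1$ to a vertex $y$. Let $m(y)$ be the number of hyperplanes dual to $s$- or $t$-edges that separate $y$ from $1$. Hyperplanes of this kind are pairwise disjoint. The *rank* of $y$ is $(m(y),|y|)$, ordered lexicographically.

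The *root* of a cube is its vertex nearest to $1$, and the rank of the cube is the rank of its root. A direction at $y$ is *inward* or *outward* according as it decreases or increases the distance to $1$. The inward directions span a simplex. The cubes rooted at $y$ correspond to the simplices of the full subcomplex $\Lambda_y$ of the link spanned by the outward directions.

*Step 1: a leading vertex.* Represent $\phi$ by a finitely supported cochain for which the maximal rank $\varrho$ of a cube in the support is as small as possible. For each of the finitely many vertices $y$ of rank $\varrho$, this cochain induces a $2$-cochain $\phi_y$ on $\Lambda_y$.

If $\phi_y$ is a coboundary, we can remove it by subtracting the coboundary of a cochain on squares rooted at $y$. The only other cubes affected have smaller rank. By minimality, some $\phi_y$ is therefore nonzero on a $2$-cycle of $\Lambda_y$. Fix this $y$. By the sign symmetry, assume $\chi(y)\ge0$.

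*Step 2: a convenient link cycle.* Let $L_y$ be $L$ with the inward port deleted, if there is one. Let $S$ be the set of non-port vertices $a$ for which both $a^\pm$ are outward. Then $\Lambda_y$ is $L_y$ with the vertices of $S$ doubled. Define $\iota:L_y\to\Lambda_y$ to fix the ports, to send $a$ to $a^-$ if $a^+$ is inward, and to send $a$ to $a^+$ otherwise.

Use the basis $a^+,\ a^+-a^-$ at each doubled vertex. This splits the augmented chain complex of $\Lambda_y$, and shows that its $2$-cycles are spanned by the cycles
$$\bigwedge_{a\in\sigma}(a^+-a^-)\wedge\iota(c).\tag{5}$$
Here $\sigma\subset S$ is a possibly empty simplex, and $c$ is a reduced integral $(2-|\sigma|)$-cycle in $\operatorname{Lk}_{L_y}\sigma$. Fix a cycle (5) on which $\phi_y$ is nonzero.

There is an integral $2$-cycle $z$ of $L$ with link $c$ at $\sigma$ such that
$$z(p)=0\quad\text{if $p$ is an inward port at $y$ adjacent to every vertex of $\sigma$.}\tag{6}$$
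If $\sigma$ is empty, take $z=c$. Otherwise no such port exists, since it would make $\operatorname{Lk}_{L_y}\sigma$ an arc or a point and force $c=0$. In that case use (L2). There are only finitely many possible inward simplices, so we may take $c$ and $z$ from fixed finite lists.

*Step 3: the cycles.* Let $\rho$ be the set of non-port vertices $a\in\operatorname{Lk}_L\sigma$ with $a^+$ inward at $y$. Then $\sigma\cup\rho$ is a simplex, and $a^-$ is outward for each of its vertices. Put
$$E=y\prod_{a\in\sigma}a^{-1}\prod_{a\in\rho}(1-a^{-1})\in\mathbb ZG,\qquad\zeta=E\,Z(z),\qquad\xi=E\,\Xi(z).$$
The element $E$ has at most eight terms, each with $\chi\ge-3$. So Lemma 5.1 bounds $\|\bar\xi\|_1$ by a uniform constant.

It remains to show that both $\zeta$ and $\xi$ consist of the cubes rooted at $y$ prescribed by (5), together with cubes of rank greater than $\varrho$. We use the following observation.

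$(*)$ *Let $B\subset\sigma\cup\rho$ and $y_B=y\prod_{b\in B}b^{-1}$. An inward direction at $y_B$ is either $b^+$ with $b\in B$, or is inward at $y$ and adjacent to every vertex of $B$.*

Indeed, all the $b^+$ are inward at $y_B$. Any other inward direction spans a cube with them, and this cube contains the parallel edge at $y$.

Each term of $E$ is $\pm y_B$ with $B\supset\sigma$. By $(*)$ and (6), every port $p$ with $z(p)\ne0$ is outward at $y_B$. So $y_B(Z(z)-O(z))$ and $y_B(\Xi(z)-O(z))$ lie beyond outward port hyperplanes, where $m>m(y)$. We need therefore only examine $E\,O(z)$.

Fix a triangle $\Delta$ in the support of $z$, and expand the factors of $E$ indexed by vertices outside $\Delta$. This writes $E\,O(\Delta)$ as a signed sum of product chains based at the vertices $y_B$ with
$$\sigma\setminus\Delta\ \subset\ B\ \subset\ (\sigma\cup\rho)\setminus\Delta .$$
The factors of each product are as follows.

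| Vertex of $\Delta$ | Factor | Its link at $y_B$ |
|---|---|---|
| $a\in\sigma$ | the ray $[-1,\infty)$ | $a^+-a^-$ |
| $a\in\rho$ | the edge from $0$ to $-1$ | $a^-$ |
| any other non-port $a$ | the ray $[0,\infty)$ | $a^+$ |
| a port $p$ | one edge | $p$ |

We claim that every direction in the last column is outward at $y_B$. Otherwise, by $(*)$, it is inward at $y$ and adjacent to $\sigma\setminus\Delta$. Its vertex lies in $\Delta$ but not in $\sigma\subset S$, and hence lies in $\operatorname{Lk}_L\sigma$. In the second row this is impossible because $a^-$ is outward at $y$. In the third it contradicts the definition of $\rho$. In the fourth it contradicts (6).

Each product is convex, so $y_B$ is its nearest vertex to $1$. Hence all its cubes have rank greater than $\varrho$, except when $B=\emptyset$ and the cube is rooted at $y$. The case $B=\emptyset$ occurs exactly for $\Delta\supset\sigma$. By the table, the cubes rooted at $y$ then add up to (5). Thus $\phi(\zeta)$ and $\phi(\xi)$ both equal the nonzero value of $\phi_y$ on (5). ∎

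### 5.4 Conclusion

Fix $k\ge1$. Let $F_*$ be the cellular chain complex of $Y^k$, a free resolution of length $2k$ for $H^k$.

Through slicing, a finitely supported top cochain $\phi$ on $Y^k$ determines a class $[\phi]\in H_c^3(X;\mathbb R)^{\otimes k}$. Suppose $[\phi]\ne0$. Apply Lemma 5.2 to one factor at a time, with $V$ the tensor product of the remaining factors. We obtain integral cycles $\zeta_i$ and real cycles $\xi_i$, with $\|\bar\xi_i\|_1\le C$, such that
$$\phi(\bar\zeta_1\times\dots\times\bar\zeta_k)=\phi(\bar\xi_1\times\dots\times\bar\xi_k)\ne0 .$$
Suppose also that $\phi=w+\delta u$, with $w$ integral and $w,u$ finitely supported. Then the left side is an integer, so
$$\|\phi\|_\infty\ge C^{-k}.\tag{7}$$

Take a nonzero integral $2$-cycle $z$ of $L$. The slice of $\Xi(z)$ is summable by Lemma 5.1. It is nonzero, because it meets the cubes at $1$ given by the triangles of $z$ without ports. Let $\mu$ be the $k$-fold product of this slice. Let $\psi$ be $\frac12C^{-k}$ times the indicator of a cell in the support of $\mu$.

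If (S) held, we could write $\psi-\psi'=w+\delta u$ with $\|\psi'\|_\infty$ arbitrarily small. Since $\mu$ is summable, $\phi=\psi-\psi'$ would then satisfy $\phi(\mu)\ne0$ and $\|\phi\|_\infty<C^{-k}$. The first condition gives $[\phi]\ne0$, so the second contradicts (7).

Thus (S) fails, and $\operatorname{asdim}H^k>2k$ by Proposition 4.1. Since $H^k$ has finite asymptotic dimension, Theorem A gives $\operatorname{asdim}H^k=2k+1$ and $\operatorname{cd}H=2$. Finally, Corollary C(5) gives $\operatorname{asdim}(H\times\mathbb Z)=3$. ∎
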